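\documentclass[12pt]{amsart}
\usepackage{fullpage,url,amssymb,enumerate}

\newcommand{\Aff}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\rholog}{\rho\log}
\newcommand{\smooth}{{\operatorname{smooth}}}
\newcommand{\tors}{{\operatorname{tors}}}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\E}{\mathbf{E}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Prob}{\mathbf{P}}
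\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem*{statementM}{Statement M}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title{Odd degree hyperelliptic curves \\ with more than one rational point}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11G30; Secondary 11G50, 14G05, 14K15}
\keywords{hyperelliptic curve, rational point, Selmer group, determinant method}

\begin{abstract}
Order by height the curves $y^2=f(x)$, where $f\in\Z[x]$ is a monic separable
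polynomial of degree $2g+1$. Poonen and Stoll showed that those with an affine
rational point have upper density at most $(12g+20)2^{-g}$. We remove the linear
factor and obtain $(4+O(g^{-1/4}))2^{-g}$. We also show that, outside a set of
density~$0$, a curve of height $H$ has no affine rational point of height at most
$H^\alpha$, for any fixed $\alpha<4^g/18$. It follows that a recently announced
effective Mordell bound implies the conjectured density $0$ for every
$g\ge5\cdot10^{10}$.
\end{abstract}

\maketitle

\section{Introduction}

Let $g\ge2$, and let $\calF_g$ be the family of smooth projective curves with an
affine equation $y^2=f(x)$, where $f\in\Z[x]$ is monic, separable and of degree
$2g+1$. Every $C\in\calF_g$ has a rational point $\infty$, and by Faltings'
theorem it has finitely many others. It is conjectured that the curves with
$C(\Q)=\{\infty\}$ have density~$1$ \cite[Remark~10.11]{PS}. Poonen and Stoll
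proved that their lower density is at least $1-(12g+20)2^{-g}$, and they indicated
a refinement to $1-(6g+11)2^{-g}$ \cite[Theorem~10.6 and Remark~10.7]{PS}.

We prove the following. Heights and densities are defined in
Section~\ref{S:notation}.
\begin{itemize}
\item The curves with $C(\Q)=\{\infty\}$ have lower density at least
\[ 1-\bigl(4+O(g^{-1/4})\bigr)2^{-g} \]
(Theorem~\ref{T:main}).
\item For each $\alpha<4^g/18$, the curves having an affine rational point
$(x_0,y_0)$ with $\hgt(x_0)\le H(C)^\alpha$ have density~$0$
(Theorem~\ref{T:height}).
\item If the effective Mordell bound announced in \cite{AA} holds, then the curves
with $C(\Q)=\{\infty\}$ have density~$1$ for every $g\ge5\cdot10^{10}$
(Theorem~\ref{T:one}).
\end{itemize}
The first two results are unconditional. The bound needed for the third is stated
in Section~\ref{S:one}. It is reported to have a machine-checked proof, which we
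have not examined, so we keep it as a hypothesis. We do not prove the conjecture
in small genus, even under this hypothesis.

Like \cite{PS}, this paper rests on the theorems of Bhargava and Gross \cite{BG}
on the $2$-Selmer group of the Jacobian $J$ of $C$. We also use the
equidistribution theorem of Laga and Thorne \cite{LT}, who proved
Theorem~\ref{T:height} in the range $\alpha<2g-1$ for polynomials of trace zero.
Our range is the larger one for $g\ge4$.

Let us explain how the factor $g$ is removed. Suppose that $J(\Q)$ is torsion-free
and that $P\in C(\Q)$ is not $\infty$. Write $P=2^mQ$ with
$Q\in J(\Q)\setminus2J(\Q)$. Following an idea of McCallum \cite{Mc}, Poonen and
Stoll use that the $2$-adic logarithms of $P$ and $Q$ have the same direction.
This confines the image of the Selmer class of $Q$ in $J(\Q_2)/2J(\Q_2)$. The
factor $g$ comes from their bound for the number of directions, modulo~$2$, of
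points of $C(\Q_2)$, and it reflects the $2g-2$ zeros of a differential.

We treat $m=0$ and $m\ge1$ separately, in the spirit of Stoll's algorithm for a
single curve \cite{St17}. If $m=0$, then the Selmer class lies in the image of
$C(\Q_2)$. As in Bhargava's work on even degree curves \cite{Bh}, this image is
very small. If $m\ge1$, then for nearly all $C$ the point $P$ lies in the residue
disk at infinity, and we show that for nearly all $C$ this whole disk has a single
direction. The difficulty is that directions are measured in the lattice
$\log J(\Q_2)$, which the singularities of the Weierstrass model distort for a
positive proportion of curves. We overcome it by constructing a differential that
vanishes to high order at the non-regular points, does not vanish at $\infty$, and
has integral values on all of $J(\Q_2)$.

The constant $4$ is the limit of this approach (Remark~\ref{R:four}), so the other
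two results need a different one. A rational point of $C$ lifts to a $2$-covering
on which $x$ has degree $2^{2g+1}$. The coverings that can occur lie in two
families over affine spaces, and up to a small error and a constant factor there
are no more parameter values than curves. We cut each parameter space into lines
and apply the determinant method of Bombieri--Pila \cite{BP} and Heath-Brown
\cite{HB} to the surface above each line. The range of exponents that this reaches
is proportional to the degree of $x$, so it is exponential in $g$. The announced
upper bound for the exponent is polynomial in $g$, and for large $g$ the two
ranges overlap. The idea of passing to unramified coverings before applying the
determinant method is taken from Ellenberg--Venkatesh \cite{EV} and
Heath-Brown--Testa \cite{HBT}, who used it on individual curves.

\begin{remark}
The results of \cite{PS} have been extended in other directions. Stoll \cite{St19}
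proved a lower bound $1-O(g^22^{-g})$ that is uniform over congruence subfamilies.
Romano and Thorne \cite{RT} obtained a positive lower density for $g=2$.
\end{remark}

\section{Notation}\label{S:notation}

Throughout, $g\ge2$ and $n=2g+1$. For $A=\Z$ or $\Z_2$, let $\calF_g(A)$ be the set
of separable polynomials $f=x^n+a_1x^{n-1}+\dots+a_n\in A[x]$. We identify $f$ with
the smooth projective model $C$ of $y^2=f(x)$, which we embed in its Jacobian $J$
using $\infty$. Let $\iota$ be the hyperelliptic involution.

For $C\in\calF_g=\calF_g(\Z)$, put $H(C)=\max_i|a_i|^{1/i}$. Let $\calF_{g,X}$ be
the set of curves with $H(C)<X$, so that $\#\calF_{g,X}\sim2^nX^{n(n+1)/2}$. The
\emph{density} of $S\subseteq\calF_g$ is the limit of
$\#(S\cap\calF_{g,X})/\#\calF_{g,X}$ as $X\to\infty$. Upper and lower densities and
averages refer to the same ordering. For a fraction in lowest terms, put
$\hgt(a/b)=\max(|a|,|b|)$.

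Let $k$ be $\Q$ or $\Q_2$, and write $L=k[x]/(f)=k[\theta]$. There is an injective
homomorphism
\begin{equation}\label{E:descent}
J(k)/2J(k)\longrightarrow L^\times/L^{\times2}
\end{equation}
that sends a point $(x_0,y_0)\in C(k)$ with $y_0\ne0$ to $x_0-\theta$; see
\cite{Sch}.

In Sections \ref{S:disk}--\ref{S:average} we take $C\in\calF_g(\Z_2)$, and implied
constants are absolute. The symbols $\Prob$ and $\E$ refer to Haar measure on the
coefficients of $f$, and a bar denotes reduction modulo~$2$. Put $G=J(\Q_2)$. The
logarithm $\log\colon G\to T_0J$ has kernel $G_\tors$, its image is a
$\Z_2$-lattice $\Lambda$, and $G\simeq\Lambda\times G_\tors$. Let
\[ \sigma\colon G/2G\longrightarrow\Lambda/2\Lambda\simeq\F_2^g \]
be the induced surjection. For nonzero $\lambda\in T_0J$, let
$\rho(\lambda)\in\Lambda/2\Lambda$ be the class of any $\Q_2$-multiple of $\lambda$
lying in $\Lambda\setminus2\Lambda$. Then $\rholog$ is the map of
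\cite[Section~4]{PS}. For $S\subseteq G$, we write $\rholog(S)$ for the image of
$S\setminus G_\tors$.

For $h\in\Z_2[x]$ of degree less than $g$, put $\omega_h=h(x)\,dx/2y$. These
differentials form a lattice in $H^0(C,\Omega^1)$. Let $M\subset T_0J$ be the dual
lattice.

\section{The residue disk at infinity}\label{S:disk}

In the coordinates $s=1/x$ and $t=y/x^{g+1}$, the curve is
$t^2=s+a_1s^2+\dots+a_ns^{n+1}$. Hence $s\in t^2+t^4\Z_2[\![t^2]\!]$, and for
$0\le j<g$ we have
\[
 -x^{g-1-j}\frac{dx}{2y}=s^j\frac{ds}{2t}
 \in t^{2j}\bigl(1+t^2\Z_2[\![t^2]\!]\bigr)\,dt .
\]
For $t\in\Qbar_2$ with $|t|<1$, let $P_t$ be the point of the residue disk at
infinity with parameter $t$. Integration gives
\begin{equation}\label{E:series}
 \log P_t=\sum_{j\ge0}\frac{t^{2j+1}}{2j+1}\,w_j,\qquad w_j\in M.
\end{equation}
Here $w_0,\dots,w_{g-1}$ is a basis of $M$, and $\langle w_0,\omega_h\rangle=-1$
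whenever $h$ is monic of degree $g-1$. The affine points of $C(\Q_2)$ with
$x\notin\Z_2$ are the $P_t$ with $0\ne t\in2\Z_2$.

\begin{lemma}\label{L:2M}
We have $2M\subseteq\Lambda$.
\end{lemma}

\begin{proof}
Let $0\le j<g$ and $q=2j+1$. The sum of the points $P_t$ over the roots of $t^q=2$
lies in $G$. The sum of the $l$-th powers of these roots is $q\,2^{l/q}$ if
$q\mid l$, and $0$ otherwise. By \eqref{E:series}, the logarithm of our point is
\[ \sum_{i\text{ odd}}\frac{2^i}{i}\,w_{(iq-1)/2}\in2w_j+8M. \]
These $g$ elements of $\Lambda$ generate $2M$, by Nakayama's lemma.
\end{proof}

\begin{proposition}\label{P:constant}
If $w_0\notin2\Lambda$, then $\rholog(P_t)=\rho(w_0)$ for all nonzero $t\in2\Z_2$.
\end{proposition}

\begin{proof}
Choose $a\ge0$ with $2^aw_0\in\Lambda\setminus2\Lambda$. By \eqref{E:series} and
Lemma~\ref{L:2M}, we have $t^{-1}\log P_t-w_0\in4M\subseteq2\Lambda$. Therefore
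$2^at^{-1}\log P_t\equiv2^aw_0\pmod{2\Lambda}$.
\end{proof}

\section{Divisor classes on the Weierstrass model}\label{S:classes}

In this section we show that the hypothesis of Proposition~\ref{P:constant} holds
with probability $1-O(g^{-3})$.

Put $R=\Z_2[x]$ and $B=R[y]/(y^2-f)$. Let $\calX$ be the projective model of $C$
obtained by gluing $\Spec B$ to the chart with coordinates $s,t$. It is smooth
along $\infty$. Its special fiber is geometrically integral because $\deg\bar f$
is odd. So $\calX$ is regular in codimension~$1$, and it is normal because it is
locally a hypersurface. Since $2B$ is prime,
\[ G=\Cl(B[1/2])=\Cl(B), \]
where a horizontal divisor $D$ corresponds to the class of $D-(\deg D)\infty$. Put
$G^0=\Pic(B)$ and $\Phi=G/G^0$.

\subsection{Small representatives}

There is a unique way to write
\[ f=f_0^2+xf_1^2+2f_2 \]
with $f_0,f_1,f_2\in R$ and with the coefficients of $f_0$ and $f_1$ in $\{0,1\}$.
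Then $\bar f'=\bar f_1^2$. Let $\psi\in\F_2[x]$ be the largest divisor of
$\bar f_1$ all of whose irreducible factors divide $\bar f_2$. By Hensel's lemma,
$f'$ has a monic factor $\phi\in R$ with $\bar\phi=\psi^2$. Put
\[ r=\deg\phi,\qquad e=1+v_2(\Res(\phi,f)),\qquad b=2r(e+1). \]
If $r>0$, let $R'$ be the semilocalization of $R$ at the maximal ideals containing
$(2,\phi)$.

\begin{lemma}\label{L:content}
If $f=V^2+UW$ with $U,V,W\in R$, then $\gcd(\bar U,\bar W)$ divides $\psi$.
\end{lemma}

\begin{proof}
We have $\bar U\bar W\ne0$, since $\bar f$ is not a square. Let $\delta\in R$ lift
the gcd, and put $\mathfrak a=(2,\delta)$, so that $UW\in\mathfrak a^2$. In
characteristic~$2$, the derivative of a multiple of $\bar\delta^2$ is again such a
multiple. Hence $\bar\delta^2$ divides $(\bar U\bar W)'=\bar f_1^2$, and
$f_1\in\mathfrak a$. Next, $(\bar V+\bar f_0)^2=x\bar f_1^2+\bar U\bar W$ shows that
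$V\pm f_0\in\mathfrak a$. Therefore
\[ 2f_2=(V-f_0)(V+f_0)+UW-xf_1^2\in\mathfrak a^2\cap2R=2\mathfrak a. \]
So $\bar\delta$ divides both $\bar f_1$ and $\bar f_2$.
\end{proof}

Call an effective divisor $D$ on $\Spec B$ \emph{small} if its ideal is $(U,y-V)$,
where $U,V\in R$, the polynomial $U$ is monic, $\bar U\mid\bar\phi$,
$\deg V<\deg U$ and $U\mid f-V^2$. In this case $D+\iota D=\divv(U)$.

\begin{lemma}\label{L:small}
Every class in $\Phi$ contains a small divisor, and $\#\Phi<2^{b+1}$.
\end{lemma}

\begin{proof}
Let $I$ be a divisorial ideal of $B$. It is a reflexive module over the regular
two-dimensional ring $R$. So it is projective, and hence free \cite{Ses}. In a
basis $\epsilon_1,\epsilon_2$, multiplication by $y$ has a matrix
\[ \Psi=\begin{pmatrix}V&W\\U&-V\end{pmatrix},\qquad V^2+UW=f. \]
Since $U\epsilon_2=(y-V)\epsilon_1$, we have $I\simeq(U,y-V)$. The $B$-module $I$
is generated by $\epsilon_1$ where $U$ is a unit, and by $\epsilon_2$ where $W$ is
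a unit. As $B[1/2]$ is regular, Lemma~\ref{L:content} shows that $I$ is invertible
outside the zero set of $(2,\phi)$. Thus $\Phi=0$ if $r=0$, and we may assume that
$r>0$. It also follows that two divisorial ideals have the same class in $\Phi$ if
they become isomorphic over $B\otimes_RR'$.

Replacing $\epsilon_1$ by $\epsilon_1+\lambda\epsilon_2$ fixes $W$ and changes
$\bar U$ to $\bar U+\bar\lambda^2\bar W$. For each irreducible $\pi\mid\bar\phi$,
require $\bar\lambda\equiv0\pmod\pi$ if $v_\pi(\bar U)\le v_\pi(\bar W)$, and
$\bar\lambda\equiv1\pmod\pi$ otherwise. After this change,
$v_\pi(\bar U)\le v_\pi(\bar W)$ for all such $\pi$. Hensel's lemma gives
$U=U_1U_2$, where $U_1$ is monic, $\bar U_1$ divides a power of $\bar\phi$, and
$U_2$ is a unit of $R'$. Then $\bar U_1$ divides $\gcd(\bar U,\bar W)$, and hence
$\bar\phi$. After reducing $V$ modulo $U_1$, we see that $(U_1,y-V)$ defines a
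small divisor with the same class in $\Phi$ as $I$.

Now take two small divisors, given by $(U,V)$ and $(U_*,V_*)$, with
$\deg U=\deg U_*$ and $(U,V)\equiv(U_*,V_*)\pmod{2^{e+1}}$. Let $\Psi$ and $\Psi_*$
be the matrices of $y$ in the bases $U,\,y-V$ and $U_*,\,y-V_*$. Since $U$ is
monic, $\Psi\equiv\Psi_*\pmod{2^{e+1}}$. The element $f'/\phi$ is a unit of $R'$,
so we can write $2^e=2c_1f+c_2f'$ with $c_1,c_2\in R'$. Put
\[ Z=c_1\Psi+c_2\frac{d\Psi}{dx},\qquad\Theta=\Psi Z+Z\Psi_*. \]
From $\Psi^2=\Psi_*^2=f$ we obtain $\Psi\Theta=\Theta\Psi_*$ and
\[ \Theta\equiv\Psi Z+Z\Psi=2c_1f+c_2f'=2^e\pmod{2^{e+1}}. \]
Thus $2^{-e}\Theta$ is congruent to the identity modulo~$2$, so it is invertible
over $R'$. It intertwines $\Psi$ and $\Psi_*$, so the two divisors have the same
class in $\Phi$. Hence $\#\Phi\le\sum_{j=0}^r2^{2j(e+1)}<2^{b+1}$.
\end{proof}

\subsection{Logarithms of line bundles}

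\begin{lemma}\label{L:log}
\hfill
\begin{enumerate}[\upshape (a)]
\item We have $\log G^0\subseteq M$.
\item Let $D$ be an effective Cartier divisor on $\Spec B$ with
$D+\iota D=\divv(U)$, where $U\in R$ is monic and $\bar U\mid\bar\phi^3$. If
$\deg h<g$ and $\phi^{9b+3}\mid h$, then
$\langle\log D,\omega_h\rangle\in2^b\Z_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The scheme $\Pic^0_{\calX/\Z_2}$ is smooth, with generic fiber $J$ and Lie algebra
$H^1(\calX,\calO)$ \cite[Chapters 8 and 9]{BLR}. The relative dualizing sheaf
$\omega_\calX$ is generated by $dx/2y$ and $ds/2t$ on the two charts, so its global
sections are the $\omega_h$. Duality therefore identifies $H^1(\calX,\calO)$ with
$M$, compatibly with reduction modulo powers of~$2$. Signs will play no role.

Let $\widehat\calX$ be the $2$-adic completion of $\calX$. Sending an additive
\v Cech cocycle $c$ on $\widehat\calX$ to the multiplicative cocycle $\exp(4c)$
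defines an analytic homomorphism $M\to\Pic^0(\calX)\subseteq G$. Its derivative is
multiplication by $4$, so its composition with $\log$ is multiplication by $4$.
Consequently, if a line bundle is given by a cocycle with values in $1+4\calO$,
then its logarithm is the class of the logarithm of that cocycle.

(a) An element of $G^0$ comes from a line bundle $\calL$ of degree $0$ on $\calX$.
Let $c$ be a cocycle for $\calL$ on $\widehat\calX$. The involution $\iota$ is the
identity modulo~$2$, so $c/\iota c$ has values in $1+2\calO$, and its square has
values in $1+4\calO$. This square represents
$(\calL\otimes\iota^*\calL^{-1})^2$, whose class in $G$ is that of $\calL^4$. Hence
$4\log\calL\in4M$.

(b) We may assume that $r>0$. Let $\calU_0\subset\widehat\calX$ be the complement of
the zeros of $\bar\phi$. Since line bundles on a semilocal scheme are trivial,
these zeros have an affine neighborhood $\calU_1$, not containing $\infty$, on
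which $D$ has an equation $u$. On $\calU_1$ the product $u\cdot\iota u$ is $U$
times a unit, and $u-\iota u$ is divisible by~$2$. So the transition function of
$\calO(D-\iota D)$ is
\[
 \frac{u}{\iota u}=1+\frac{(u-\iota u)u}{u\cdot\iota u}=1+\frac{2z}{U},
 \qquad z\in\calO(\calU_1).
\]
As in (a), it follows that $\log D$ is represented by
\[
 c=\frac14\log\Bigl(\bigl(1+2z/U\bigr)^2\Bigr)
  =\sum_{i\ge1}\frac{(-2)^{i-1}}{i}\,\frac{z^i}{U^i}\in\calO(\calU_0\cap\calU_1).
\]
We have $v_2(2^{i-1}/i)\ge i/2-1$, so the terms with $i\ge2b+2$ vanish modulo
$2^b$. Also $\phi^3\in(2,U)$, so $h\in(2,U)^{3b+1}\subseteq(2^b,U^{2b+1})$. Thus,
modulo $2^b$, the cocycle $c\,\omega_h$ extends to a section of $\omega_\calX$ on
$\calU_1$. It is then a coboundary, and the pairing vanishes modulo $2^b$.
\end{proof}

\begin{proposition}\label{P:primitive}
If $(9b+3)r\le g-1$, then $w_0\notin2\Lambda$.
\end{proposition}

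\begin{proof}
Choose a monic multiple $h$ of $\phi^{9b+3}$ of degree $g-1$, and define
$\ell\colon G\to\Q_2$ by $\ell(Q)=\langle\log Q,\omega_h\rangle$. Since
$\langle w_0,\omega_h\rangle=-1$, it suffices to prove that $\ell(G)\subseteq\Z_2$.
Lemma~\ref{L:log}(a) gives $\ell(G^0)\subseteq\Z_2$.

Choose a small divisor $D_\gamma$ in each class $\gamma\in\Phi$. For
$\gamma,\gamma'\in\Phi$, the divisor $D_\gamma+D_{\gamma'}+\iota D_{\gamma+\gamma'}$
is trivial in $\Phi$, so it is Cartier, and Lemma~\ref{L:log}(b) applies to it.
This says that $\gamma\mapsto\ell(D_\gamma)$ is a homomorphism
$\Phi\to\Q_2/2^b\Z_2$. Its image is a $2$-group of order less than $2^{b+1}$, so it
is killed by $2^b$. Hence $\ell(D_\gamma)\in\Z_2$ for all $\gamma$.
\end{proof}

\subsection{Random curves}

\begin{corollary}\label{C:primitive}
We have $w_0\notin2\Lambda$ outside a subset of $\calF_g(\Z_2)$ of measure
$O(g^{-3})$.
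\end{corollary}

\begin{proof}
Put $N=\lceil6\log_2g\rceil$. The polynomial $\bar f_1$ is uniformly distributed
among monic polynomials of degree $g$. Independently, $\bar f_2$ is uniformly
distributed among polynomials of degree at most $2g$. Write
$|\delta|=2^{\deg\delta}$ for nonzero $\delta\in\F_2[x]$. Then
$\Prob(\psi=\delta)\le|\delta|^{-1}|\rad\delta|^{-1}$, so
\[
 \Prob(\deg\psi\ge N)\le2^{-N/2}\sum_\delta\frac1{|\delta|^{1/2}\,|\rad\delta|}
 =2^{-N/2}\prod_\pi\Bigl(1+\frac1{|\pi|(|\pi|^{1/2}-1)}\Bigr)=O(g^{-3}),
\]
where $\pi$ runs over the irreducible polynomials.

Now fix $a_1,\dots,a_{n-1}$. This fixes the $2g$ roots $\beta$ of $f'$. For each of
them, the values of $a_n$ with $v_2(f(\beta))\ge N$ lie in one coset of $2^N\Z_2$.
So with probability at least $1-2g\,2^{-N}$ we have $v_2(f(\beta))<N$ for all
$\beta$, and then $e\le1+rN$.

Outside a set of measure $O(g^{-3})$, we therefore have $r<2N$ and
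$(9b+3)r=O(N^4)$. For large $g$, Proposition~\ref{P:primitive} applies.
\end{proof}

\section{Average number of admissible classes}\label{S:average}

Let $\Sigma_0$ be the image of $C(\Q_2)$ in $G/2G$, and put
\[
 \Sigma_1=\rholog\bigl(C(\Q_2)\cap2G\bigr),\qquad
 \Sigma=\Sigma_0\cup\sigma^{-1}\bigl(\{0\}\cup\Sigma_1\bigr)\subseteq G/2G.
\]
We call the classes in $\Sigma$ \emph{admissible}.

\begin{lemma}\label{L:criterion}
Let $C\in\calF_g$. If $J(\Q)$ is torsion-free and $C(\Q)\ne\{\infty\}$, then some
nonzero element of $\Sel_2J$ has admissible image in $G/2G$.
\end{lemma}

\begin{proof}
Write a point $P\ne\infty$ of $C(\Q)$ as $2^mQ$ with $Q\in J(\Q)\setminus2J(\Q)$.
The Selmer class of $Q$ is nonzero. If $m=0$, its image lies in $\Sigma_0$. If
$m\ge1$, then either $\sigma(Q)=0$ or
$\sigma(Q)=\rholog(Q)=\rholog(P)\in\Sigma_1$.
\end{proof}

Let $\calC$ be the minimal proper regular model of $C$ over $\Z_2$, and put
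$d=\#\calC^\smooth(\F_2)$. We use two estimates of Poonen and Stoll:
\begin{equation}\label{E:PS}
 \#\rholog(C(\Q_2))\le5d+6g-6,\qquad\Prob(d\ge N)=O(N^{-2}).
\end{equation}
The first is \cite[Proposition~5.4]{PS}. For the second,
\cite[Lemma~9.2 and the proofs of Lemmas 9.5 and~9.6]{PS} bound $d-1$ by a sum of
two random variables, each of which is at least $N$ with probability at most
$16/N^2$, for every $g$. Thus $\E d^{3/2}=O(1)$, and H\"older's inequality gives
\begin{equation}\label{E:Holder}
 \E(d\,Y)=O\bigl((\E Y^3)^{1/3}\bigr)
\end{equation}
for every nonnegative random variable $Y$.

\begin{lemma}\label{L:Sigma0}
We have $\E\bigl(\#\Sigma_0/\#G[2]\bigr)=O(g^{-1/4})$.
\end{lemma}

\begin{proof}
The embedding of $C$ in $J$ extends to a morphism from $\calC^\smooth$ to the
N\'eron model. Let $K_j\subseteq G$ be the kernel of reduction modulo $2^j$ on the
N\'eron model. The formal logarithm shows that $K_3=2K_2$. Hence the map
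$C(\Q_2)\to G/2G$ factors through $\calC^\smooth(\Z/8\Z)$, and $\#\Sigma_0\le4d$.

For nonzero $\delta\in\F_2[x]$, let $\nu(\delta)$ be the number of distinct
irreducible factors of $\delta$. By Hensel's lemma, $f$ has at least $\nu(\bar f)$
irreducible factors over $\Q_2$, so $\#G[2]\ge2^{\nu(\bar f)-1}$. Comparing Euler
products, we find
\[
 \sum_\delta8^{-\nu(\delta)}(z/2)^{\deg\delta}=(1-z)^{-1/8}\,\Xi(z),
\]
with $\Xi$ holomorphic for $|z|<\sqrt2$. The coefficient of $z^n$ is
$\E8^{-\nu(\bar f)}$, which is therefore $O(n^{-7/8})$. Now \eqref{E:Holder}, with
$Y=2^{-\nu(\bar f)}$, gives the bound $O(g^{-7/24})$.
\end{proof}

\begin{lemma}\label{L:Sigma1}
We have $\E\#\Sigma_1\le1+O(g^{-1})$.
\end{lemma}

\begin{proof}
Suppose that $C(\Q_2)\cap2G$ contains a point $(x_0,y_0)$ with $x_0\in\Z_2$ and
$y_0\ne0$. By \eqref{E:descent}, we have $x_0-\theta=\beta^2$ for some $\beta\in L$.
The element $\beta$ is integral, so its characteristic polynomial
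$\chi(z)=\chi_0(z^2)+z\chi_1(z^2)$ lies in $\Z_2[z]$. Taking the norm of
$\beta^2-z^2$ gives
\[ f(x_0-z^2)=\chi(z)\chi(-z)=\chi_0(z^2)^2-z^2\chi_1(z^2)^2 . \]
So $f$ modulo $4$ is determined by $x_0$ modulo $4$ and $\chi$ modulo $2$. This
leaves at most $4\cdot2^n$ of the $4^n$ classes of $f$ modulo~$4$.

Exclude these classes and the set in Corollary~\ref{C:primitive}. Together they
have measure $O(g^{-3})$. For the remaining curves, every non-torsion point of
$C(\Q_2)\cap2G$ is some $P_t$, so $\#\Sigma_1\le1$ by Proposition~\ref{P:constant}.
By \eqref{E:PS} and \eqref{E:Holder}, the excluded curves contribute
$O(g^{-1})+O(g\cdot g^{-3})$ to the average.
\end{proof}

\begin{proposition}\label{P:average}
We have $\E\bigl(\#\Sigma/\#(G/2G)\bigr)\le\bigl(2+O(g^{-1/4})\bigr)2^{-g}$.
\end{proposition}

\begin{proof}
Since $\#(G/2G)=2^g\,\#G[2]$, the ratio is at most
$2^{-g}\bigl(\#\Sigma_0/\#G[2]+1+\#\Sigma_1\bigr)$. Apply the last two lemmas.
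\end{proof}

\section{Points of bounded height in a family of curves}\label{S:det}

In this section and the next, implied constants may depend on all data that are
fixed as $X\to\infty$.

\subsection{Auxiliary polynomials}

The following is a form of Heath-Brown's $p$-adic determinant method \cite{HB}.

\begin{lemma}\label{L:det}
Fix integers $q,D\ge1$, real numbers $\gamma,\kappa>0$, and distinct monomials
$\mu_1,\dots,\mu_N$ in $z_1,\dots,z_{q+1}$. Let $\nu$ be the least possible sum of
the degrees of $N$ distinct monomials in $q$ variables, and assume that
$\gamma\nu>\kappa$.

Let $X$ be large. Let $F\in\Z[z_1,\dots,z_{q+1}]$ have degree at most $D$ and
coefficients bounded by $X^D$. Let $S\subset\Q^{q+1}$ be a set of zeros of $F$ at
which $\partial F/\partial z_{q+1}\ne0$ and whose coordinates have height at most
$X^D$. Suppose that for all $s_1,\dots,s_N\in S$, the numerator of
$\det(\mu_i(s_j))$ has absolute value at most $X^\kappa$. Then $S$ is covered by the
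zero sets of $O(X^{q\gamma})$ nonzero polynomials $\sum c_i\mu_i$ with integer
coefficients of size $X^{O(1)}$.
\end{lemma}

\begin{proof}
For $s\in S$, multiply the denominators of the coordinates of $s$ and the numerator
of $(\partial F/\partial z_{q+1})(s)$. The product is a nonzero integer of absolute
value at most $X^c$, with $c$ fixed. Choose $\lfloor c/\gamma\rfloor+1$ primes
between $X^\gamma$ and $2X^\gamma$. For each $s$, one of them, say $p$, does not
divide the product. Sort the points $s$ according to $p$ and $s\bmod p$. The last
coordinate of $s\bmod p$ is a simple root of a polynomial of degree at most $D$
determined by the other coordinates. So there are $O(X^{q\gamma})$ classes.

By Hensel's lemma, the points of one class are parametrized by power series over
$\Z_p$ in $q$ variables, evaluated on $(p\Z_p)^q$. Take $s_1,\dots,s_N$ in this class
and expand $\det(\mu_i(s_j))$ by multilinearity in the rows. A nonzero term must
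involve $N$ distinct monomials in the $q$ variables, so the determinant lies in
$p^\nu\Z_p$. As $p^\nu>X^\kappa$, it vanishes. Thus the vectors $(\mu_i(s))_i$, for
$s$ in the class, span a proper subspace of $\Q^N$. Cramer's rule, applied to a
basis chosen among them, gives the $c_i$.
\end{proof}

\subsection{Families without a rational section}

Recall that a subset of $\Q^m$ is \emph{thin} if it lies in the image of the
rational points under a morphism of varieties $\mathcal H\to\Aff^m_\Q$ whose generic
fiber is finite and has no rational point. The integral points of a thin set have
closure of measure $0$ in $\widehat\Z^m$ \cite[Sections 9.1 and 13.2]{Se}. So they
have density $0$ in boxes all of whose sides tend to infinity.

Let $m\ge2$ and $K=\Q(t_1,\dots,t_m)$. Let $k_i\subset\overline K$ be the algebraic
closure of the field generated by the $t_j$ with $j\ne i$.

\begin{proposition}\label{P:family}
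Let $\calY\to\Aff^m_\Q$ be a morphism of affine varieties, and let $\xi$ be a regular
function on $\calY$. Suppose that the generic fiber $Y$ is a smooth geometrically
integral curve, that $\xi\colon Y\to\Aff^1_K$ is finite of degree $d$, and that
\begin{enumerate}[\upshape (i)]
\item $Y(k_i(t_i))$ is finite for some $i$;
\item $Y(K)=\emptyset$.
\end{enumerate}
Fix $0<\alpha<d/36$ and $c,e_1,\dots,e_m\ge1$. Let $\calB_X$ be the set of
$\bt\in\Z^m$ with $|t_j|\le cX^{e_j}$ for all $j$. Then the number of
$\bt\in\calB_X$ for which some $P\in\calY_\bt(\Q)$ satisfies
$\hgt(\xi(P))\le X^\alpha$ is $o(\#\calB_X)$.
\end{proposition}

\begin{proof}
We may assume that $i=1$ in (i). Write $t=t_1$ and $\bt'=(t_2,\dots,t_m)$.

\emph{Step 1: reduction to a line.}
Choose a regular function $\eta$ on $Y$ with $K(Y)=K(\xi,\eta)$. After multiplying
$\eta$ by a nonzero element of $\Z[\bt]$, we may assume that it comes from a regular
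function on $\calY$ and that its minimal polynomial $F$ over $K(\xi)$ lies in
$\Z[\bt,\xi,\eta]$. This polynomial is monic of degree $d$ in $\eta$. The relation
$F=0$ holds on $\calY$ above a dense open subset of $\Aff^m$, and we discard the
$\bt$ outside that subset. Write $F_\eta=\partial F/\partial\eta$. The subscheme
$F_\eta=0$ of $Y$ is finite, and it has no $K$-point by (ii). After discarding a
thin set of $\bt$, we therefore need only consider points with $F_\eta\ne0$.

The curve $Y$ is the normalization of the plane curve $F=0$, and the two agree where
$F_\eta\ne0$. Let $E$ be a constant, to be fixed in Step~2. The solutions of
\begin{equation}\label{E:section}
 F(t,\bt',\xi,\eta)=0,\qquad F_\eta(t,\bt',\xi,\eta)\ne0
\end{equation}
in rational functions $\xi,\eta$ of $t$ of degree at most $E$ are parametrized by a
variety over the $\bt'$-space. To see this, write each function as a reduced
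fraction with monic denominator, and separate cases according to the degrees. By
(i) and (ii), the generic fiber of this variety is finite and has no rational
point. So, for $\bt'$ outside a thin set, \eqref{E:section} has no solution in
$\Q(t)$ of degree at most $E$. By the Bertini--Noether theorem, we may also assume
that $F$ stays irreducible in $\Q[t,\xi,\eta]$ when $\bt'$ is specialized.

Fix such a $\bt'$ in the box, and regard $F$ as a polynomial in $t,\xi,\eta$. Replace
$X$ by $cX^{e_1}$, which only weakens the condition on $\hgt(\xi)$. Let $S$ be the
set of solutions $(t,\xi,\eta)\in\Z\times\Q^2$ of \eqref{E:section} with $|t|\le X$
and $\hgt(\xi)\le X^\alpha$. It suffices to show that $t$ takes $o(X)$ values on $S$,
uniformly in $\bt'$. The coefficients of $F$ are $X^{O(1)}$, and hence so is
$\hgt(\eta)$ on $S$.

\emph{Step 2: covering $S$ by curves.}
Since $\alpha<d/36$, we can fix $\gamma$ with
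$\frac32\sqrt{\alpha/d}<\gamma<\frac14$. For a large integer $l$, take the
$N=\lceil2\alpha l\rceil\,l\,d$ monomials
\[ t^i\xi^j\eta^k,\qquad0\le i<\lceil2\alpha l\rceil,\quad0\le j<l,\quad0\le k<d. \]
After the denominators in each column are cleared, the entries in the row of
$t^i\xi^j\eta^k$ are bounded by $X^{i+\alpha l+c_0}$, with $c_0$ independent of $l$.
The average of $i$ is at most $\alpha l$. So in Lemma~\ref{L:det}, with $q=2$, we
may take $\kappa=N(2\alpha l+c_0+1)$. On the other hand, as $l\to\infty$,
\[ \nu\sim\frac{(2N)^{3/2}}3\sim\frac43\sqrt{\alpha d}\;lN. \]
Thus $\gamma\nu>\kappa$ for some $l$, which we fix. The lemma covers $S$ by
$O(X^{2\gamma})$ surfaces $\Gamma=0$. Each $\Gamma$ has degree less than $d$ in
$\eta$, so $\Res_\eta(F,\Gamma)\ne0$. By B\'ezout's theorem, $F=\Gamma=0$ is a curve
whose degree is bounded independently of $X$ and $\bt'$. Let $E$ be this bound.

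\emph{Step 3: counting on one curve.}
Let $Z$ be a $\Q$-irreducible component of one of these curves that meets $S$. If
$t$ is constant on $Z$, then $Z$ contributes one value of $t$. Otherwise, by the
choice of $\bt'$, the functions $\xi$ and $\eta$ on $Z$ do not both lie in $\Q(t)$.
Put $z=\xi$ if $\xi\notin\Q(t)$, and $z=\eta$ otherwise. Let $F_1\in\Z[t,z]$ be the
primitive irreducible polynomial vanishing on $Z$. Then $\deg_zF_1\ge2$.

The degree of $F_1$ is bounded and its coefficients are $X^{O(1)}$. Indeed, these
two properties pass to factors. If $z=\xi$, then $F_1$ divides
$\Res_\eta(F,\Gamma)$. If instead $\xi=u(t)/v(t)$ with $u,v$ coprime in $\Z[t]$, then
$v\xi-u$ divides that resultant, and $F_1$ divides the nonzero polynomial
$v^{\deg F}F(t,u/v,z)$.

Discard the $O(1)$ points with $F_1=\partial F_1/\partial z=0$, and fix $\gamma'$
with $\frac12<\gamma'<1-2\gamma$. Apply Lemma~\ref{L:det} to $F_1$, with $q=1$ and
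the $N'=2l'$ monomials $t^i$ and $t^iz$ for $0\le i<l'$. Now $\nu=N'(N'-1)/2$, and we
may take $\kappa=N'(N'/4+c_1)$ with $c_1$ independent of $l'$. So
$\gamma'\nu>\kappa$ when $l'$ is large. Each of the resulting $O(X^{\gamma'})$
polynomials has degree at most $1$ in $z$, so it has $O(1)$ zeros in common with
$F_1$.

Altogether, $t$ takes $O(X^{2\gamma+\gamma'})=o(X)$ values on $S$.
\end{proof}

\section{Two families of $2$-coverings}\label{S:coverings}

We apply Proposition~\ref{P:family} to two families. Over $\overline K$, the generic
fiber of each is the affine curve
\begin{equation}\label{E:cover}
 u_j^2=\xi-\theta_j\qquad(1\le j\le n),
\end{equation}
where $\theta_1,\dots,\theta_n\in\overline K$ are algebraically independent over $\Q$.

\begin{lemma}\label{L:cover}
A family with this property satisfies the hypotheses of
Proposition~\ref{P:family} with $d=2^n$, except possibly \textup{(ii)}.
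\end{lemma}

\begin{proof}
Since the $\theta_j$ are distinct, the curve \eqref{E:cover} is smooth and integral,
and $\xi$ is finite of degree $2^n$. Setting $y=\prod u_j$ gives a finite map to the
genus $g$ curve $y^2=\prod(\xi-\theta_j)$. The cross-ratio
$(\theta_3-\theta_1)/(\theta_2-\theta_1)$ of four of its branch points is
transcendental over $\Q$. So some $\partial/\partial t_i$ does not annihilate it, and
it does not lie in $k_i$. The hyperelliptic curve therefore cannot be defined over
$k_i$. By the theorem of Manin and Grauert \cite{Ma,Gr}, it has finitely many points
over each finite extension of $k_i(t_i)$ over which it is defined. This gives (i).
\end{proof}

In the rest of this section, fix $0<\alpha<2^n/36$. Call $(x_0,y_0)\in C(\Q)$
\emph{low} if $y_0\ne0$ and $\hgt(x_0)\le H(C)^\alpha$.

\subsection{The trivial class}

\begin{proposition}\label{P:trivial}
The curves $C\in\calF_g$ with a low point in $2J(\Q)$ have density~$0$.
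\end{proposition}

\begin{proof}
Over the space $\Aff^n$ of monic polynomials $f$, let $\calY$ parametrize the pairs
$(\xi,\beta)$, where $\beta$ is a polynomial in $z$ of degree less than $n$ and
\[ \beta(z)^2\equiv\xi-z\pmod{f(z)}. \]
Evaluating at the roots of $f$ puts the generic fiber in the form \eqref{E:cover}.

If $(\xi,\beta)\in Y(K)$, then $\xi$ and the norm of $\beta$ are the coordinates of an
affine $K$-point $P$ of the generic curve. The ring $K[x,y]/(y^2-f)$ is a
localization of the polynomial ring $\Q[a_1,\dots,a_{n-1},x,y]$, so it is factorial.
Thus $P-\infty$ is principal, which is impossible in positive genus. So (ii) holds.

By \eqref{E:descent}, a low point in $2J(\Q)$ gives a point of $\calY_f(\Q)$ with
$\xi=x_0$. Apply Proposition~\ref{P:family} with $e_j=j$.
\end{proof}

\subsection{Nontrivial classes}

Give $\Z^n$ the symmetric bilinear form $(\ ,\ )$ whose Gram matrix has $1$ on the
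antidiagonal and $0$ elsewhere. Let $\SO_n$ be its special orthogonal group. Let
$\calV\simeq\Aff^{n(n+1)/2}$ be the space of self-adjoint operators, and let
$\calV_0$ be the subspace of trace zero. The group $\SO_n$ acts on both by
conjugation. We use the following results.

\begin{enumerate}[(A)]
\item (\cite{BG}; for integrality in this form, \cite[Sections 1 and 4]{LT}.) Let
$f\in\calF_g$ have $a_1=0$. Then $J(\Q)/2J(\Q)$ injects into the set of
$\SO_n(\Q)$-orbits in $\calV_0(\Q)$ with characteristic polynomial $f$, and each
orbit in the image meets $\calV_0(\Z)$. The orbit of a point $(x_0,y_0)$ with
$y_0\ne0$ is that of multiplication by $\theta$ on $L$, with the form
$\Tr\bigl((x_0-\theta)\lambda\mu/f'(\theta)\bigr)$.
\end{enumerate}
An operator with separable characteristic polynomial is \emph{irreducible} if it is
not in the orbit attached to $0\in J(\Q)$. Its \emph{height} is that of its
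characteristic polynomial.
\begin{enumerate}[(A)]
\setcounter{enumi}{1}
\item (\cite[Section 10]{BG} and \cite[Sections 2.5 and 3.2]{LT}.) The number of
irreducible $\SO_n(\Z)$-orbits in $\calV_0(\Z)$ of height less than $X$ is asymptotic
to a constant times $X^{n(n+1)/2-1}$. To each $T\in\calV_0(\R)$ with distinct
eigenvalues is attached, equivariantly, an inner product $H_T$ on $\R^n$ for which
$T$ is normal. It is a point of the symmetric space $\mathcal D$ of $\SO_n(\R)$. As
$T$ runs through the irreducible orbits ordered by height, $H_T$ becomes
equidistributed in $\SO_n(\Z)\backslash\mathcal D$ for the invariant probability
measure.
\end{enumerate}

\begin{lemma}\label{L:box}
For each $\varepsilon>0$ there is a constant $c$ with the following property. For
large $X$, all but at most $\varepsilon X^{n(n+1)/2-1}$ of the irreducible orbits in
$\calV_0(\Z)$ of height less than $X$ contain a matrix with entries bounded by $cX$.
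\end{lemma}

\begin{proof}
By (B), there is a compact subset of $\mathcal D$ such that all but this many orbits
contain a $T$ with $H_T$ in that subset. Since $T$ is normal for $H_T$, its operator
norm for $H_T$ equals its spectral radius, which is $O(X)$. The inner products in a
compact set are uniformly comparable to the standard one.
\end{proof}

Now let $\calY\to\calV$ parametrize the pairs $(\xi,v)\in\Aff^1\times\Aff^n$ such that
\begin{equation}\label{E:adj}
 \bigl(v,\adj(z-T)\,v\bigr)=\xi-z
\end{equation}
as polynomials in $z$, where $\adj$ denotes the adjugate.

\begin{lemma}\label{L:second family}
This family satisfies the hypotheses of Proposition~\ref{P:family} with $d=2^n$.
\end{lemma}

\begin{proof}
Let $f$ be the characteristic polynomial of the generic $T$, and let $\theta_j$ be its
roots. Over $\overline K$, the operator $T$ has an orthonormal eigenbasis. In this
basis, the left side of \eqref{E:adj} is $\sum_jv_j^2f(z)/(z-\theta_j)$. So
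\eqref{E:adj} is equivalent to the equations $f'(\theta_j)v_j^2=\xi-\theta_j$, and
Lemma~\ref{L:cover} applies.

It remains to check (ii). By (i), the set of rational sections
$T\mapsto(\xi(T),v(T))$ of $\calY\to\calV$ over $\Qbar$ is finite. The group
$\SO_n(\Qbar)$ acts on this set. It is generated by its root subgroups, which are
divisible, so it acts trivially. Every section therefore satisfies
$v(\gamma T\gamma^{-1})=\gamma v(T)$. Given a section, choose $T\in\calV(\Qbar)$ with
distinct eigenvalues at which it is defined. The stabilizer of $T$ contains every
even change of signs of an eigenbasis, so $v(T)=0$. This contradicts \eqref{E:adj}.
\end{proof}

\begin{proposition}\label{P:nontrivial}
The curves $C\in\calF_g$ with a low point outside $2J(\Q)$ have density~$0$.
\end{proposition}

\begin{proof}
Let $f\in\calF_{g,X}$ have such a point $(x_0,y_0)$. The polynomial
$f^*(x)=n^{2n}f\bigl((x-na_1)/n^2\bigr)$ lies in $\calF_g$, has trace zero and height
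$O(X)$, and defines an isomorphic curve. On that curve our point has $x$-coordinate
$x_0^*=n^2x_0+na_1$. By (A), it gives an irreducible $T^*\in\calV_0(\Z)$ with
characteristic polynomial $f^*$. Let $v\in\Q^n$ correspond to $1$ in the algebra
$\Q[x]/(f^*)$, and let $\theta_j^*$ be the roots of $f^*$. Lagrange interpolation gives
\[
 \bigl(v,\adj(z-T^*)v\bigr)
 =\sum_j\frac{x_0^*-\theta_j^*}{(f^*)'(\theta_j^*)}\cdot\frac{f^*(z)}{z-\theta_j^*}
 =x_0^*-z .
\]
Put $T=T^*-na_1\in\calV(\Z)$. Then $(n^2x_0,v)\in\calY_T(\Q)$. The eigenvalues of $T$
are $n^2$ times the roots of $f$, so $T$ determines $f$. We are free to move
$(T^*,v)$ by $\SO_n(\Z)$.

Let $\varepsilon>0$. The pair $(f^*,a_1)$ determines $f$, and there are $O(X)$ values
of $a_1$. By Lemma~\ref{L:box}, after omitting $O(\varepsilon X^{n(n+1)/2})$
polynomials $f$, we may assume that the entries of $T$ are $O_\varepsilon(X)$. Choose
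$\alpha'$ with $\alpha<\alpha'<2^n/36$, so that $\hgt(n^2x_0)\le X^{\alpha'}$ for large
$X$. By Lemma~\ref{L:second family} and Proposition~\ref{P:family}, there are only
$o(X^{n(n+1)/2})$ possibilities for $T$. The upper density in question is therefore
$O(\varepsilon)$ for every $\varepsilon>0$.
\end{proof}

\section{The main results}

\subsection{Removing the linear factor}

\begin{theorem}\label{T:main}
There is an absolute constant $c$ such that, for every $g\ge2$, the curves
$C\in\calF_g$ with $C(\Q)=\{\infty\}$ have lower density at least
\[ 1-\bigl(4+c\,g^{-1/4}\bigr)2^{-g}. \]
\end{theorem}

\begin{proof}
A \emph{congruence class} is a coset of some $(2^j\Z_2)^n$ contained in
$\calF_g(\Z_2)$. We use the following facts from \cite[Section~8]{PS}.
\begin{enumerate}[(1)]
\item The curves with $J(\Q)_\tors\ne0$ have density $0$ (Proposition~8.4).
\item Every open subset of $\calF_g(\Z_2)$ is a disjoint union of \emph{trivializing}
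congruence classes $\calU$. Over such a class, the groups $J(\Q_2)$ are identified
analytically with one group $G=\Z_2^g\times G_\tors$, and $\log$ with the first
projection (Lemma~8.3).
\item There is a closed set $Z\subset\calF_g(\Z_2)$ of measure $0$ such that $\rholog$
extends to a continuous function on the space of pairs $(C,P)$ with
$C\in\calU\setminus Z$ and $P\in C(\Q_2)$. On this space $\rholog$ is undefined only
at Weierstrass points (Proposition~8.5 and the proof of Proposition~8.7).
\item As $C$ varies in $\calF_g\cap\calU$, the average number of nonzero elements of
$\Sel_2J$ with a given image in $G/2G$ is $2/\#(G/2G)$. This is
\cite[Theorems 11.1 and 12.4]{BG}, in the form given in
\cite[proof of Theorem~8.10 and Remark~8.11]{PS}.
\end{enumerate}

On the space in (3), the map $(C,P)\mapsto(P\bmod2G,\ \rholog P)$ is continuous, with
values in a finite set. The projection to $\calU\setminus Z$ is proper and open, so
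the set of values taken on $C(\Q_2)$ is a locally constant function of $C$. Removing
the Weierstrass points does not change this set. Hence $\Sigma$ is locally constant
on $\calU\setminus Z$.

Let $\varepsilon>0$. Choose finitely many disjoint trivializing classes, of total
measure greater than $1-\varepsilon$, on each of which $\Sigma$ is constant. By (1),
(4) and Lemma~\ref{L:criterion}, the curves in one such class with
$C(\Q)\ne\{\infty\}$ have relative upper density at most $2\,\#\Sigma/\#(G/2G)$. Sum
over the classes and let $\varepsilon\to0$. The upper density of the curves with
$C(\Q)\ne\{\infty\}$ is then at most $2\E\bigl(\#\Sigma/\#(G/2G)\bigr)$, and
Proposition~\ref{P:average} completes the proof.
\end{proof}

\begin{remark}\label{R:four}
One cannot lower the constant $4$ by shrinking $\Sigma$ on $2$-adic grounds. Identify
$G$ with $\Lambda\times G_\tors$. For small $t\ne0$ we have $P_t=(2^m\lambda,0)$, where
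$m$ is large and $\lambda\in\Lambda$ reduces to $\rho(w_0)$. For every $\tau$ of
$2$-power order, repeated doubling takes both $(\lambda,\tau)$ and $(2\lambda,\tau)$ to
$P_t$. Their classes make up a fraction $2\cdot2^{-g}$ of $G/2G$, which is the main
term in Proposition~\ref{P:average}.
\end{remark}

\subsection{Heights of the remaining points}

\begin{theorem}\label{T:height}
Fix $g\ge2$ and $0<\alpha<4^g/18$. The curves $C\in\calF_g$ having an affine rational
point $(x_0,y_0)$ with $\hgt(x_0)\le H(C)^\alpha$ have density~$0$.
\end{theorem}

\begin{proof}
The polynomials with a rational root form a thin set, so we may assume that
$y_0\ne0$. Since $4^g/18=2^n/36$, Propositions \ref{P:trivial}
and~\ref{P:nontrivial} apply.
\end{proof}

\subsection{Density $1$ in large genus}\label{S:one}

Alp\"oge and an anonymous collaborator have announced an effective form of Faltings'
theorem \cite{AA}. We need only its case over $\Q$, in the form recorded in
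\cite[Section~2.1]{As}. According to that paper, Sutherland reports that a Lean proof
of the statement has passed its checks.

\begin{statementM}
Let $F\in\Q[x,y]$ be absolutely irreducible of total degree at most $D$, with
coefficients of logarithmic height at most $\eta$. Suppose that the curve $F=0$ has
geometric genus at least $2$. Then every rational zero $(x_0,y_0)$ of $F$ satisfies
\[
 \log\max\{\hgt(x_0),\hgt(y_0)\}\le(15D)^{2\cdot10^9}(1+\eta)+(15D)^{4\cdot10^{16}}.
\]
\end{statementM}

\begin{theorem}\label{T:one}
Assume Statement~M. Then for every $g\ge5\cdot10^{10}$, the curves $C\in\calF_g$ with
$C(\Q)=\{\infty\}$ have density~$1$.
\end{theorem}

\begin{proof}
Apply Statement~M to $y^2-f(x)$, with $D=n$ and $\eta=n\log H(C)$. Put
$\alpha=2n(15n)^{2\cdot10^9}$. For all but finitely many $C\in\calF_g$, every affine
rational point satisfies $\hgt(x_0)\le H(C)^\alpha$. We have
\[ \log_2(36\alpha)\le(2\cdot10^9+2)\log_2(15n). \]
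The right side is less than $n$ when $n=10^{11}$, because
$\log_2(15\cdot10^{11})<41$. The same holds for larger $n$, since $n/\log_2(15n)$ is
increasing. So $\alpha<2^n/36$, and Theorem~\ref{T:height} applies.
\end{proof}

\begin{remark}
The constants in Statement~M affect only the threshold for $g$. By
Theorem~\ref{T:height}, the conjecture in any given genus $g\ge2$ is equivalent to the
following assertion: for some $\alpha<4^g/18$ and for all $C$ in a set of density~$1$,
every affine rational point has $\hgt(x_0)\le H(C)^\alpha$.
\end{remark}

\end{document}
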